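\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Rm}{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Dir}{\mathcal D}
\newcommand{\El}{\mathcal E}

\begin{document}

\title{A Variational Construction of Distinct Elastic Equilibria\\ with the Same Boundary Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that the pure displacement problem of nonlinear elasticity can have several smooth, injective, orientation preserving solutions, for a homogeneous body homeomorphic to a ball and a strictly polyconvex, frame-indifferent, isotropic energy. This answers Problem 8 of Ball's list in the negative, under the physical constraints. Uniqueness fails on every smooth bounded domain of $\R^3$, and on some simply connected planar domains. On an ellipsoid we obtain a continuum of smooth equilibria, and also a continuum of global minimizers. The proof rests on the Dirichlet energy with a prescribed multiplier for the Jacobian, also used by Gaia, Orriols and Rivi\`ere to construct Hamiltonian stationary surfaces.}

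\medskip
\noindent{\bf Math. Class. 74B20, 74G35, 74G60, 35J57, 35B32}

\section{Introduction}

A homogeneous elastic body occupying a bounded domain $\Om\subset\R^n$, $n=2$ or $3$, stores the energy
\[
E(u)=\int_\Om W(\nabla u)\,dx .
\]
By a \emph{deformation} we mean a smooth embedding $u:\ov\Om\to\R^n$ with $\det\nabla u>0$. The \emph{pure displacement problem} asks for deformations such that
\be\label{0.1}
\left\{\begin{array}{ll}
\dv DW(\nabla u)=0&\mbox{in }\Om\\[2mm]
u=\psi&\mbox{on }\p\Om .
\end{array}\right.
\ee
A solution of the first equation is an \emph{equilibrium}. The energy is \emph{strictly polyconvex} if $W(F)$ is a strictly convex function of the minors of $F$.

Buckling destroys uniqueness when part of the boundary is free. When the whole boundary is held the situation is less clear, and J.~M.~Ball asked the following in \cite[Problem 8]{Ball02}:
\begin{center}
\emph{if $W$ is strictly polyconvex and $\Om$ is homeomorphic to a ball,\\ is a sufficiently smooth solution of \eqref{0.1} unique?}
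\end{center}
Uniqueness holds among solutions with small strain, by a theorem of John \cite{John}. It also holds for affine data on star-shaped domains, by a theorem of Knops and Stuart \cite{KS}. Conditions under which a given equilibrium is the unique minimizer are found in \cite{Zh,SS,DB}. In the other direction, annuli carry infinitely many equilibria, distinguished by a winding number \cite{PS}, and Bevan and Deane \cite{BD} found multiple equilibria for energies depending on $x$. The closest earlier result is due to Spadaro \cite{Sp}, who used minimal surfaces to produce strictly polyconvex planar problems with two analytic minimizers. His maps are not orientation preserving embeddings, and his energies do not blow up as $\det F\to0$. To our knowledge the question has remained open for deformations in the above sense.

We consider energies
\be\label{0.2}
W(F)=W_0(F)+h(\det F),\qquad \det F>0,
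\ee
where $W_0\in C^\infty(\R^{n\times n})$, $h\in C^\infty(0,\infty)$ is convex, and for some $c_0,C_0>0$
\be\label{0.3}
\left\{\begin{array}{ll}
W_0(F)=\frac12|F|^2+O(|F|^3)&\mbox{as }F\to0\\[2mm]
h''(J)\ge c_0J^{-2},\quad J|h'''(J)|+J^2|h''''(J)|\le C_0\,h''(J)&\mbox{for }0<J\le1 .
\end{array}\right.
\ee
In particular $W\to+\infty$ as $\det F\to0$ with $F$ bounded. The usual compressible neo-Hookean and Mooney--Rivlin energies have this form. An example for $n=3$, with $b,c>0$, is
\be\label{0.4}
W(F)=\frac12|F|^2+\frac b2|\cof F|^2+\frac c2(\det F)^2-(1+2b+c)\log\det F .
\ee
It is strictly polyconvex, frame-indifferent, isotropic, and stress free at the identity. For $n=2$ the same is true of \eqref{0.4} with $b=0$. We also consider the incompressible neo-Hookean material, whose equilibria are the deformations $u$ for which there is a pressure $G$ with
\be\label{0.5}
\Delta u+\cof\nabla u\,\nabla G=0,\qquad \det\nabla u=1\qquad\mbox{in }\Om .
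\ee

Our main result is the following.
\begin{Th}\label{th-1}
Let $W$ satisfy \eqref{0.2} and \eqref{0.3}.
\begin{itemize}
\item[(i)] Let $n=3$. On every smooth bounded domain there are two distinct equilibrium deformations with the same boundary values.
\item[(ii)] Let $n=3$. There is an ellipsoid of revolution $\El$, independent of $W$, which carries a continuum of equilibrium deformations with the same boundary values.
\item[(iii)] Let $n=2$. There is a smooth bounded simply connected domain which carries two distinct equilibrium deformations with the same boundary values.
\end{itemize}
The same three statements hold for the incompressible system \eqref{0.5}.\hfill$\Box$
\end{Th}

Uniqueness also fails for global minimizers in Ball's existence class
\[
\mathcal A_\psi=\{v\in H^1(\El,\R^3)\ ;\ \cof\nabla v\in L^2,\ \det\nabla v>0\mbox{ a.e.},\ v=\psi\mbox{ on }\p\El\}.
\]
\begin{Th}\label{th-2}
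Let $n=3$ and $W(F)=\frac12|F|^2+\frac b2|\cof F|^2+h(\det F)$ with $b>0$. Assume that $h$ is as above, and that $h(J)\ge cJ^m-C$ for some $c,C>0$ and $m>1$. Then there is a deformation $\psi$ of $\ov\El$ such that $E$ has a continuum of minimizers in $\mathcal A_\psi$. Each of them is injective outside a null set.\hfill$\Box$
\end{Th}
\begin{Rm}
Both theorems apply to \eqref{0.4}. We do not claim that the minimizers of theorem~\ref{th-2} are smooth, nor that the smooth equilibria of theorem~\ref{th-1} are minimizers.\hfill$\Box$
\end{Rm}

The functional we use also appears in the work of Gaia, Orriols and Rivi\`ere \cite{GOR} on Hamiltonian stationary surfaces. They prescribe a function $G$ in advance, which reduces a nonlinear system to the linear equation satisfied by the critical points of
\be\label{0.6}
L_G(v)=\int_\Om\Big(\frac12|\nabla v|^2+G\det\nabla v\Big)dx ,
\ee
and they analyse this functional mode by mode. For $G=-\log|x|$ on the disc, the mode $e^{ik\theta}$ carries the weight $k(k+1)$. This weight is nonnegative only because $k$ is an integer, a fact which reflects the optimal Wente inequality \cite{Top}. Gaia, Li and Orriols \cite{GLO} recently used the same weights to prove that the stable Schoen--Wolfson cones are minimizing.

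The first equation in \eqref{0.5} is the Euler--Lagrange equation of $L_G$, with the pressure as multiplier. In elasticity the positivity of such functionals has been used to prove minimality \cite{SS,DB,BKV}. We look instead for explicit solutions for which \emph{a frequency of negative weight becomes admissible}. For the torsion of a solid about an axis, the frequency is measured along the axis. The weight is again a multiple of $k(k+1)$, but now $k=-\frac12$ is allowed. In the plane we take a multivalued harmonic function $G$ and cut along a logarithmic spiral. In both cases we obtain an injective equilibrium which is unstable although its whole boundary is clamped. A variational bifurcation argument turns this instability into non-uniqueness. Finally, under strong compression every material satisfying \eqref{0.3} is close to the incompressible neo-Hookean one.

The two explicit solutions are classical: they are Rivlin's torsion and a member of the Singh--Pipkin family \cite{SiPi}. The instability of twisted cylinders with a \emph{free} lateral surface goes back to Green and Spencer \cite{GS}. The bifurcation argument is a version of Krasnosel'skii's principle for potential operators (see \cite{Ki}). The lower bound in section~\ref{sec-min} adapts Brenier's proof of the least action principle for ideal fluids \cite{Br}.

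\subsection{Open Problems}
\begin{itemize}
\item Can the planar domain in theorem~\ref{th-1} be taken convex?
\item Can two distinct smooth deformations with the same boundary values both be global minimizers for \eqref{0.4} on a domain homeomorphic to a ball?
\end{itemize}

\section{Preliminaries}

\subsection{Notation and elliptic theory}
Domains are bounded, connected and smooth. We fix $\alpha\in(0,1)$. The space $C^{2,\alpha}_0$ consists of vector fields vanishing on the boundary, and $C^{1,\alpha}_\#$ of functions with zero mean. The $L^2$ norm is denoted $\|\cdot\|$. We use the Piola identity $\dv\cof\nabla u=0$ without comment.

We write points of $\R^3$ as $(\zeta,z)$ with $\zeta=re^{i\theta}\in\C$, and vector fields as $\vp=(\vp_\perp,\vp_3)$. The rotations $R$ about the $z$-axis act on maps by $\vp\mapsto R^{-1}\vp(R\,\cdot)$ and on functions by composition. Fixed points of this action are called \emph{axisymmetric}. The orbit of a map which is not axisymmetric is a continuum.

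We use the following classical facts (see \cite{ADN}, \cite[Chapter 6]{Mo} and \cite{GM}).
\begin{itemize}
\item[(E1)] A second order system in divergence form with smooth coefficients, satisfying the strict Legendre--Hadamard condition, obeys G\aa rding's inequality. It defines a Fredholm operator of index zero from $C^{2,\alpha}_0$ to $C^{\alpha}$.
\item[(E2)] If $B(y)$ is a smooth, symmetric, positive definite matrix, the Stokes operator $(X,q)\mapsto(-\dv(B\nabla X)+\nabla q,\dv X)$ is an isomorphism from $C^{2,\alpha}_0\times C^{1,\alpha}_\#$ to $C^\alpha\times C^{1,\alpha}_\#$.
\item[(E3)] Weak solutions of these linear problems with smooth data are smooth up to the boundary. So are $C^{2,\alpha}$ solutions (with $C^{1,\alpha}$ pressure) of smooth nonlinear problems whose linearization has a principal part of one of these two types.
\end{itemize}
Recall also that a smooth map which is $C^1$-close to a deformation is a deformation.

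\subsection{The multiplier functional}
Let $(u,G)$ be a smooth solution of \eqref{0.5} on $\ov\Om$, with $u$ a deformation, and set $\Dir(v)=\frac12\|\nabla v\|^2$. Then $u$ is a critical point of $L_G$, and $L_G-\Dir$ is constant on maps of Jacobian one. The second variation of $L_G$ at $u$ and the linearized constraint are
\be\label{1.1}
\begin{array}{l}
\displaystyle Q(\vp)=\int_\Om|\nabla\vp|^2+G\,D^2\!\det(\nabla u)[\nabla\vp,\nabla\vp]\ dx ,\\[4mm]
T=\{\vp\in H^1_0(\Om,\R^n)\ ;\ \cof\nabla u:\nabla\vp=0\}.
\end{array}
\ee
A field $\vp\in H^1_0$ lies in $T$ if and only if $X=\vp\circ u^{-1}$ is divergence free. This is also equivalent to $\vp=\nabla u\,Y$ with $\dv Y=0$. Hence $T\cap C_c^\infty$ is dense in $T$. We say that $u$ is \emph{unstable} on $\Om$ if $Q(\vp)<0$ for some $\vp\in T\cap C_c^\infty(\Om)$.

\begin{Lm}\label{lm-Q}
\begin{itemize}
\item[(a)] If $G=P\circ u$ and $\vp\in T$, then $Q(\vp)=\int_\Om|\nabla\vp|^2-D^2P(u)[\vp,\vp]\,dx$.
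\item[(b)] For $\vp\in T\cap C^\infty_c(\Om)$ there are deformations $u^\sigma$ of Jacobian one, equal to $u$ near $\p\Om$, with $\Dir(u^\sigma)=\Dir(u)+\frac{\sigma^2}2Q(\vp)+o(\sigma^2)$ as $\sigma\to0$.
\item[(c)] Let $V\subset H^1_0$ be a closed subspace with $Q>0$ on $(V\cap T)\setminus\{0\}$. Then there are $c,C>0$ such that
\be\label{1.2}
Q(\vp)+C\,\|\cof\nabla u:\nabla\vp\|^2\ge c\,\|\nabla\vp\|^2\qquad\forall\,\vp\in V .
\ee
\end{itemize}
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-Q}.} (a) Let $X=\vp\circ u^{-1}$. Since $\dv X=0$, the second derivative of $\det(I+\sigma\nabla X)$ at $\sigma=0$ is $-\p_iX_j\p_jX_i=-\p_i\p_j(X_iX_j)$. Multiply by $P$, integrate over $u(\Om)$, and integrate by parts twice.

(b) Let $u^\sigma$ be $u$ followed by the flow of $X$ at time $\sigma$. Then $\Dir(u^\sigma)-\Dir(u)=L_G(u^\sigma)-L_G(u)$, and $u$ is critical for $L_G$.

(c) An integration by parts gives $Q(\vp)=\|\nabla\vp\|^2+R(\vp)$, where
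\[
R(\vp)=-\int_\Om\big(D\cof(\nabla u)[\nabla\vp]\,\nabla G\big)\cdot\vp\ dx
\]
is weakly continuous on $H^1_0$. If \eqref{1.2} fails, there are $\vp_j\in V$ with $\|\nabla\vp_j\|=1$ and $Q(\vp_j)+j\|\cof\nabla u:\nabla\vp_j\|^2\le1/j$. A weak limit $\vp$ lies in $V\cap T$ and satisfies $1+R(\vp)\le0$. Hence $\vp\ne0$ and $Q(\vp)\le0$, a contradiction.\hfill$\Box$

\subsection{The linearized system}
Up to the sign of the first component, the linearization of \eqref{0.5} is
\[
\mathcal S(\vp,\gamma)=\big(-\Delta\vp-\cof\nabla u\,\nabla\gamma-D\cof(\nabla u)[\nabla\vp]\,\nabla G\ ,\ \cof\nabla u:\nabla\vp\big).
\]
It maps $C^{2,\alpha}_0\times C^{1,\alpha}_\#$ to $C^\alpha\times C^{1,\alpha}_\#$. Its first component satisfies
\be\label{1.3}
\int_\Om\mathcal S_1(\vp,\gamma)\cdot\chi\ dx=Q(\vp,\chi)\qquad\forall\,\chi\in T .
\ee
In the variable $y=u(x)$, the operator $\mathcal S$ is a Stokes operator with $B=\nabla u\nabla u^T$, plus a compact term which vanishes if $G=0$. By (E2) it is Fredholm of index zero. We call $(u,G)$ \emph{nondegenerate} if $\mathcal S$ is invertible. The analytic Fredholm theorem gives the next lemma.

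\begin{Lm}\label{lm-nondeg}
Let $(u_t,G_t)_{t\in\R}$ be a real analytic family of solutions of \eqref{0.5} on $\ov\Om$, with $G_0=0$. Then $(u_t,G_t)$ is nondegenerate for all $t$ outside a discrete set.\hfill$\Box$
\end{Lm}

\section{Unstable clamped equilibria}

\subsection{The case of dimension three}
For $\ep>0$ and $\tau\in\R$ let
\be\label{2.1}
u_\tau(\zeta,z)=(\ep^{-1}e^{i\tau z}\zeta,\ \ep^2z),\qquad P(y)=\frac{\tau^2}2|y_\perp|^2,\qquad G_\tau=P\circ u_\tau .
\ee
This is an axisymmetric diffeomorphism of $\R^3$ of Jacobian one. We have $\cof\nabla u_\tau\nabla G_\tau=\nabla P(u_\tau)=-\Delta u_\tau$, so \eqref{0.5} holds. Lemma~\ref{lm-Q} gives, on any domain,
\be\label{2.2}
Q(\vp)=q_\tau(\vp):=\int|\nabla\vp|^2-\tau^2|\vp_\perp|^2\ dx\qquad\forall\,\vp\in T .
\ee
For $\vp_\perp=e^{i\tau z}e^{2ik\tau z}f(\zeta)$ there holds $|\p_z\vp_\perp|^2-\tau^2|\vp_\perp|^2=4\tau^2k(k+1)|f|^2$. The best frequency is $k=-\frac12$, for which $\vp_\perp$ does not oscillate. It remains to satisfy the constraint.

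\begin{Lm}\label{lm-twist}
Let $a\in C_c^\infty(\Om)$ be an axisymmetric function, and let $\tau_1>0$ satisfy $\|\nabla\p_za\|<\tau_1\|\p_za\|$. If $\ep$ is small enough, then $u_\tau$ is unstable on $\Om$ for all $\tau$ near $\tau_1$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-twist}.} In the variable $y=u_\tau(x)$ we have $\p_{y_\perp}=\ep e^{-i\tau z}\p_\zeta$ and $\p_{y_3}=\ep^{-2}(\p_z-\tau\p_\theta)$, where $\p_{y_\perp}$ and $\p_\zeta$ are complex derivatives. The constraint therefore reads
\[
2\ep^3\re\big(e^{-i\tau z}\p_\zeta\vp_\perp\big)+(\p_z-\tau\p_\theta)\vp_3=0 .
\]
We take
\[
\vp_\perp=\p_za,\qquad \vp_3=-2\ep^3\re\big(e^{-i\tau z}\p_\zeta a\big)=-\ep^3\cos(\theta+\tau z)\,\p_ra .
\]
This field is smooth and compactly supported. It satisfies the constraint, because $\p_z-\tau\p_\theta$ annihilates $\theta+\tau z$. By \eqref{2.2},
\[
Q(\vp)=\|\nabla\p_za\|^2-\tau^2\|\p_za\|^2+O(\ep^6),
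\]
uniformly for bounded $\tau$.\hfill$\Box$

\medskip
On a long ellipsoid the instability appears while all axisymmetric modes still have positive weight.

\begin{Lm}\label{lm-ell}
There are $\ell,\ep>0$ such that the following holds on $\El=\{r^2+z^2/\ell^2<1\}$.
\begin{itemize}
\item[(a)] The map $u_\tau$ is unstable for all $\tau$ near $\tau_1=2.9$.
\item[(b)] For $|\tau|\le3$ and every axisymmetric $\vp\in H^1_0(\El,\R^3)$ we have $q_\tau(\vp)\ge\frac13\|\nabla\vp\|^2$.
\end{itemize}
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-ell}.} The first two distinct Dirichlet eigenvalues of the unit disc are $j_{0,1}^2<6$ and $j_{1,1}^2>14$. Choose a radial test function $f$ on the disc with $\|\nabla f\|^2<7\|f\|^2$. Let $a=f(\zeta)\chi(z/\ell)$, where the test function $\chi\not\equiv0$ is supported so close to $0$ that $a\in C_c^\infty(\El)$. The quotient $\|\nabla\p_za\|^2/\|\p_za\|^2$ is less than $7+\ell^{-2}\|\chi''\|^2/\|\chi'\|^2$. For large $\ell$ this is less than $8<\tau_1^2$, and lemma~\ref{lm-twist} gives (a).

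If $\vp$ is axisymmetric, then $e^{-i\theta}\vp_\perp$ does not depend on $\theta$. On each horizontal disc the Rayleigh quotient of $\vp_\perp$ is therefore at least $j_{1,1}^2$. Hence $q_\tau(\vp)\ge(1-\frac9{14})\|\nabla\vp\|^2$.\hfill$\Box$

\subsection{The case of dimension two}
Identify $\R^2$ with $\C$ and write $x=e^{s+i\theta}$. The first equation in \eqref{0.5} is conformally invariant. In these coordinates it reads
\[
u_{ss}+u_{\theta\theta}=i\,(G_s\,u_\theta-G_\theta\,u_s).
\]
Up to the sign of $G$, this is the linear equation of \cite{GOR}. For $\kappa\in\R$ it has the solution
\be\label{2.3}
u_\kappa=e^{(1+i\kappa)s+i\theta},\qquad G_\kappa=-\kappa^2s-2\kappa\,\theta ,
\ee
since both sides equal $(2i\kappa-\kappa^2)u_\kappa$. The map $u_\kappa(x)=x|x|^{i\kappa}$ is a diffeomorphism of $\C\setminus\{0\}$ of Jacobian one. The pressure is single valued on the complement of a logarithmic spiral,
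\[
\Sigma=\{e^{s+i\theta}\ ;\ 0<\theta+s<2\pi\}.
\]
The pair $(s,y)$, with $y=\theta+s$, maps $\Sigma$ diffeomorphically onto $\R\times(0,2\pi)$.

\begin{Lm}\label{lm-spiral}
There is a domain $\Om\Subset\Sigma$, which is an ellipse in the coordinates $(s,y)$, on which $u_\kappa$ is unstable for all $\kappa$ near $3$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-spiral}.} For $n=2$ we have $Q=2L_G$. For $\vp\in C_c^\infty(\Sigma)$ we use $2\im(\ov\vp_s\vp_\theta)=\p_s\im(\ov\vp\vp_\theta)-\p_\theta\im(\ov\vp\vp_s)$ to obtain
\[
Q(\vp)=\int|\vp_s|^2+|\vp_\theta|^2+\kappa^2\im(\ov\vp\vp_\theta)-2\kappa\im(\ov\vp\vp_s)\ ds\,d\theta .
\]
With $\vp=e^{i(\kappa s+\theta)}\phi$ this becomes
\be\label{2.4}
Q(\vp)=\int|\phi_s|^2+|\phi_\theta|^2+(2+\kappa^2)\im(\ov\phi\phi_\theta)+|\phi|^2\ ds\,d\theta .
\ee
For a real $\eta\in C_c^\infty(\Sigma)$ and $f=e^s\eta$, the field
\[
\vp=\nabla u_\kappa\,\nabla^\perp f=e^{-2s}\big(f_s\,\p_\theta u_\kappa-f_\theta\,\p_su_\kappa\big)
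\]
belongs to $T$. It corresponds to $\phi=-\eta_\theta+i(\eta+\eta_s-\kappa\eta_\theta)$.

Let $\kappa=3$ and $\eta=\chi(s/\ell)H(y)$, with $\chi\in C_c^\infty(\R)$, $\int\chi^2=1$ and $H\in C_c^\infty(0,2\pi)$. Then $\phi=\chi(s/\ell)\phi^0(y)+O(1/\ell)$ in $C^1$, where $\phi^0=-H'+i(H-2H')$. Hence $Q(\vp)=\ell\,I(H)+O(1)$ as $\ell\to\infty$, with
\[
I(H)=\int_0^{2\pi}2|(\phi^0)'|^2+11\im\big(\ov{\phi^0}(\phi^0)'\big)+|\phi^0|^2\,dy=\int_0^{2\pi}10H''^2-15H'^2+H^2\,dy .
\]
The function $1-\cos y$ belongs to $H^2_0(0,2\pi)$, and
\[
I(1-\cos y)=10\pi-15\pi+3\pi=-2\pi .
\]
By density we can choose $H\in C_c^\infty(0,2\pi)$ with $I(H)<0$, and then $\ell$ with $Q(\vp)<0$. With $\eta$ fixed, the inequality persists for $\kappa$ near $3$. Finally, the support of $\eta$ lies in an ellipse whose closure is contained in the strip.\hfill$\Box$

\medskip
In \eqref{2.4}, for $\kappa=3$, the mode $\phi=e^{iky}$ has weight $2k^2+11k+1$. The field built from $1-\cos y$ has the frequencies $k=-1,0,1$, with squared amplitudes $2,1,1$ and weights $-8,1,14$. The negative mode prevails.

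\section{The incompressible case}

\begin{Lm}\label{lm-bif-inc}
Let $(u_t,G_t)_{0\le t\le t_1}$ be a smooth family of solutions of \eqref{0.5} on $\ov\Om$, with $u_0$ linear and $u_{t_1}$ unstable. Then there are $t_j\to t_0\in[0,t_1]$ and smooth solutions $(u'_j,G'_j)$ of \eqref{0.5} such that
\[
u_j'\ne u_{t_j},\qquad u_j'=u_{t_j}\mbox{ on }\p\Om,\qquad (u_j',G_j')\to(u_{t_0},G_{t_0})\mbox{ in }C^{2,\alpha}\times C^{1,\alpha}.
\]
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-bif-inc}.} Call $t$ \emph{good} if $u_t$ is a strict local minimizer of $\Dir$, in the $C^{2,\alpha}$ topology, among maps of Jacobian one with the same boundary values. The value $0$ is good, and $t_1$ is not, by lemma~\ref{lm-Q}(b). Let $t_0$ be a boundary point of the good set in $[0,t_1]$, and assume that the conclusion fails at $t_0$. From now on $Q$, $T$ and $\mathcal S$ refer to $t_0$.

For good $t$, the second variation at $u_t$ is nonnegative on $\nabla u_t\,Y$ for every divergence free $Y\in C_c^\infty(\Om)$. Passing to the limit gives $Q\ge0$ on $T$. Let $K=\{\vp\in T\,;\,Q(\vp)=0\}$. Its elements satisfy $Q(\vp,\chi)=0$ for all $\chi\in T$, so with a suitable pressure they solve $\mathcal S(\vp,\gamma)=0$. Thus $K$ is a finite dimensional space of smooth fields. Let $\Pi$ be the $L^2$ projection onto $K$.

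\medskip
\noindent{\bf Step 1: reduction to $K$.} For $\xi\in K$ we look for $(\vp,\gamma,\nu)\in C_0^{2,\alpha}\times C^{1,\alpha}_\#\times K$ with
\be\label{3.1}
\left\{\begin{array}{l}
-\Delta(u_t+\vp)-\cof\nabla(u_t+\vp)\,\nabla(G_t+\gamma)=\nu\\[2mm]
\det\nabla(u_t+\vp)-1=0,\qquad\Pi\vp=\xi .
\end{array}\right.
\ee
The function $\det\nabla(u_t+\vp)-1$ always has zero mean, and the linearization of \eqref{3.1} at $t=t_0$ and the origin is Fredholm of index zero. It is injective. Indeed, suppose $\mathcal S(\vp,\gamma)=(\nu,0)$ and $\Pi\vp=0$. Taking $\chi=\vp$ in \eqref{1.3} gives $Q(\vp)=0$, so $\vp\in K$ and $\vp=0$. Taking $\chi=\nu$ then gives $\nu=0$, and hence $\gamma=0$.

The implicit function theorem provides a smooth solution $(\vp,\gamma,\nu)(t,\xi)$ near $(t_0,0)$, which vanishes for $\xi=0$. Put
\[
e_t(\xi)=\Dir(u_t+\vp(t,\xi))-\Dir(u_t).
\]
The derivatives of $\vp$ in $\xi$ satisfy the linearized constraint at $u_t+\vp$. Testing \eqref{3.1} with them gives $\nabla e_t=\nu$. A critical point $\xi\ne0$ of $e_t$ therefore gives a solution of \eqref{0.5} different from $u_t$, which is smooth by (E3). By our assumption there is $\delta>0$ such that, for $|t-t_0|\le\delta$, the origin is the only critical point of $e_t$ in $\{|\xi|\le\delta\}$.

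\medskip
\noindent{\bf Step 2: comparison.} Let $\vp'\in C^{2,\alpha}_0$ be small, with $\det\nabla(u_t+\vp')=1$. Put $\xi=\Pi\vp'$, $\vp=\vp(t,\xi)$, $\Gamma=G_t+\gamma(t,\xi)$ and $\chi=\vp'-\vp$. Then $\Pi\chi=0$. The first variation of $L_\Gamma$ at $u_t+\vp$ in the direction $\chi$ is $\int\nu\cdot\chi=0$. Taylor's formula gives
\be\label{3.2}
\begin{array}{l}
\Dir(u_t+\vp')-\Dir(u_t+\vp)=L_\Gamma(u_t+\vp')-L_\Gamma(u_t+\vp)=\frac12Q(\chi)+o(1)\|\nabla\chi\|^2,\\[3mm]
\|\cof\nabla u_{t_0}:\nabla\chi\|=o(1)\|\nabla\chi\| ,
\end{array}
\ee
where $o(1)\to0$ as $(t,\vp')\to(t_0,0)$. The second line holds because both maps have Jacobian one. By \eqref{1.2} with $V=\ker\Pi$,
\[
\Dir(u_t+\vp')-\Dir(u_t)\ge e_t(\xi)+\frac c4\|\nabla\chi\|^2 .
\]
Hence, for $t$ near $t_0$, the value $t$ is good if and only if $0$ is a strict local minimum of $e_t$. There are good values arbitrarily close to $t_0$. By lemma~\ref{lma-1} in the Appendix, all values near $t_0$ are then good. This contradicts the choice of $t_0$.\hfill$\Box$

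\medskip
\noindent{\bf Proof of theorem~\ref{th-1} for the system \eqref{0.5}.} For (i), translate $\Om$ so that it contains the origin, and choose any axisymmetric $a\in C_c^\infty(\Om)$ with $a\not\equiv0$. Lemma~\ref{lm-twist} applies for large $\tau_1$ and small $\ep$. We conclude by lemma~\ref{lm-bif-inc} for the family \eqref{2.1} with $0\le\tau\le\tau_1$. For (iii) we use the family \eqref{2.3} with $0\le\kappa\le3$, on the domain of lemma~\ref{lm-spiral}. In both cases $u_j'$ is a deformation for large $j$.

For (ii) we use \eqref{2.1} on $\El$ with $0\le\tau\le2.9$. It suffices to show that $u'_j$ is not axisymmetric for large $j$, since its orbit then consists of equilibria with the same boundary values. Suppose that $\chi=u_j'-u_{t_j}$ is axisymmetric. Expand $L_{G_{t_j}}$ at its critical point $u_{t_j}$, and $L_{G_j'}$ at its critical point $u_j'$, as in \eqref{3.2}. Both $\Dir(u_j')-\Dir(u_{t_j})$ and its opposite equal $\frac12Q(\chi)+o(1)\|\nabla\chi\|^2$, and the second line of \eqref{3.2} holds. By lemma~\ref{lm-ell}(b), the inequality \eqref{1.2} holds on axisymmetric fields. Hence $\chi=0$ for large $j$, a contradiction.\hfill$\Box$

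\section{The general case}

In this section $W$ satisfies \eqref{0.2} and \eqref{0.3}. For a deformation $v$ we write
\[
Q_v(\vp)=\int D^2W(\nabla v)[\nabla\vp,\nabla\vp]\,dx .
\]

\subsection{Strong compression}
For small $\la>0$ let
\be\label{4.1}
h_\la(J)=\la^{-2}\big(h(\la^nJ)-h(\la^n)-\la^nh'(\la^n)(J-1)\big).
\ee
Then $h_\la(1)=h_\la'(1)=0$. On $[\frac12,2]$ the assumption \eqref{0.3} gives
\be\label{4.2}
h_\la''(J)=\la^{2n-2}h''(\la^nJ)\ge\frac{c_0}{4\la^2},\qquad|h_\la'''|+|h_\la''''|\le C\,h_\la'' .
\ee
Let $\Theta_\la$ be the inverse of $h'_\la$ restricted to this interval. By \eqref{4.2}, its domain exhausts $\R$ and $\Theta_\la\to1$ in $C^3_{loc}(\R)$ as $\la\to0$. Moreover
\[
R_\la(F):=\la^{-1}DW_0(\la F)-F\longrightarrow0\qquad\mbox{in }C^\infty_{loc}.
\]
The map $v=\la w$ is an equilibrium as soon as, for some function $\Gamma$,
\be\label{4.3}
\Delta w+\dv R_\la(\nabla w)+\cof\nabla w\,\nabla\Gamma=0,\qquad\det\nabla w-\Theta_\la(\Gamma)=0 .
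\ee
For $\la=0$ we set $R_0=0$ and $\Theta_0=1$, and \eqref{4.3} becomes \eqref{0.5}.

\begin{Lm}\label{lm-persist}
Let $(u,G)$ be a nondegenerate solution of \eqref{0.5} on $\ov U$, which is unstable on a domain $\Om\subset U$. Then there is an equilibrium deformation $v$ of $\ov U$ such that $D^2W(\nabla v)$ satisfies the strict Legendre--Hadamard condition and $Q_v(\vp)<0$ for some $\vp\in C_c^\infty(\Om)$.

Suppose in addition that $U$, $u$ and $G$ are axisymmetric, and that $Q>0$ on the nonzero axisymmetric elements of $T$. Then $v$ can be chosen axisymmetric, with $Q_v(\vp)\ge c\|\nabla\vp\|^2$ for some $c>0$ and all axisymmetric $\vp\in H^1_0(U)$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-persist}.} We solve \eqref{4.3} with $w=(1+\mu)u+\vp$ and $\Gamma=G+\gamma$. The left hand sides define a map
\[
N_\la:\ (\vp,\gamma,\mu)\in C_0^{2,\alpha}\times C^{1,\alpha}_\#\times\R\ \longrightarrow\ C^\alpha\times C^{1,\alpha},
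\]
and $N_\la\to N_0$ in $C^1$ on bounded sets. We have $N_0(0)=0$. The differential $DN_0(0)$ is invertible: the mean of its second component is $n\mu$, and once $\mu$ is known it remains to invert $\mathcal S$. For small $\la$, the map $N_\la$ therefore has exactly one zero in a fixed small ball, and this zero tends to $0$. We obtain solutions $(w_\la,\Gamma_\la)\to(u,G)$ in $C^{2,\alpha}\times C^{1,\alpha}$. In the symmetric case they are axisymmetric, by uniqueness.

Let $v=\la w_\la$. We have $D^2W_0(\nabla v)\to I$ uniformly, the function $h$ is convex, and the determinant is affine along rank-one lines. So the strict Legendre--Hadamard condition holds for small $\la$. By (E3) the map $v$ is smooth, and it is a deformation.

The functions $\la^{n-2}h'(\det\nabla v)$ and $\Gamma_\la$ differ by a constant. This constant does not contribute to $Q_v$, because the determinant is a null Lagrangian. Hence, uniformly for $\vp\in H^1_0(U)$,
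\be\label{4.4}
Q_v(\vp)=Q(\vp)+o(1)\|\nabla\vp\|^2+\int_Uh''_\la(\det\nabla w_\la)\,(\cof\nabla w_\la:\nabla\vp)^2\,dx .
\ee
Let $X\in C_c^\infty(u(\Om))$ be divergence free, with $Q(X\circ u)<0$. For small $\la$ the field $\vp=X\circ w_\la$ belongs to $C^\infty_c(\Om)$, and the last integral in \eqref{4.4} vanishes for it. Since $\vp\to X\circ u$ in $H^1$, we get $Q_v(\vp)<0$ for small $\la$.

Finally, let $C$ be the constant of \eqref{1.2} for axisymmetric fields. For small $\la$ we have $h_\la''\ge2C$ on $[\frac12,2]$. The last integral in \eqref{4.4} is then at least $C\|\cof\nabla u:\nabla\vp\|^2-o(1)\|\nabla\vp\|^2$, which proves the last assertion.\hfill$\Box$

\subsection{Shrinking the domain}
\begin{Lm}\label{lm-bif}
Let $v$ be an equilibrium deformation of $\ov U$ along which the strict Legendre--Hadamard condition holds. Let $\Phi_\rho:\ov\Om\to\ov U$, $0<\rho\le1$, be a smooth family of embeddings. Assume that the diameter of $\Om_\rho=\Phi_\rho(\Om)$ tends to $0$ with $\rho$, and that $Q_v(\vp)<0$ for some $\vp\in C_c^\infty(\Om_1)$. Then there are $\rho_j\to\rho_0\in(0,1]$ and smooth equilibria $v_j\ne v$ on $\ov{\Om_{\rho_j}}$ such that $v_j=v$ on $\p\Om_{\rho_j}$ and $\|v_j-v\|_{C^{2,\alpha}}\to0$.
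\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-bif}.} Call $\rho$ \emph{good} if $v$ is a strict $C^{2,\alpha}$ local minimizer of the energy on $\Om_\rho$ for its own boundary values. For small $\rho$, freezing the coefficients and using Plancherel's theorem shows that $Q_v$ is coercive on $H^1_0(\Om_\rho)$. So small values are good, while $1$ is not. Let $\rho_0$ be a boundary point of the good set in $(0,1]$, and assume that the conclusion fails at $\rho_0$.

For small $\vp\in C^{2,\alpha}_0(\ov\Om)$ put
\[
\mathcal F(\rho,\vp)=\int_{\Om_\rho}W\big(\nabla v+\nabla(\vp\circ\Phi_\rho^{-1})\big)-W(\nabla v)\,dx .
\]
After a change of variables, this is the integral over $\Om$ of a smooth function of $(\rho,x,\nabla\vp)$, which satisfies the strict Legendre--Hadamard condition. Its $L^2$ gradient $N(\rho,\vp)\in C^\alpha$ is smooth, and $N(\rho,0)=0$. Its Hessian at $(\rho_0,0)$ is nonnegative, because $\rho_0$ is a limit of good values. Let $K$ be the kernel of this Hessian and $\Pi$ the $L^2$ projection onto $K$. By (E1) and (E3), the space $K$ is finite dimensional and consists of smooth fields, and the Hessian is coercive on $H^1_0\cap\ker\Pi$.

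As in Step 1 of lemma~\ref{lm-bif-inc}, the system
\[
N(\rho,\vp)=\nu\in K,\qquad\Pi\vp=\xi
\]
has an injective linearization of index zero. It therefore has a smooth solution $(\vp,\nu)(\rho,\xi)$ near $(\rho_0,0)$, which vanishes for $\xi=0$. The function $e_\rho(\xi)=\mathcal F(\rho,\vp(\rho,\xi))$ has gradient $\nu$. By our assumption, $0$ is its only critical point in a fixed ball, for all $\rho$ near $\rho_0$.

Coercivity on $\ker\Pi$ persists for $(\rho,\vp)$ near $(\rho_0,0)$. For small $\vp'$ and $\xi=\Pi\vp'$, Taylor's formula then gives
\[
\mathcal F(\rho,\vp')\ge e_\rho(\xi)+c\,\|\nabla(\vp'-\vp(\rho,\xi))\|^2 .
\]
So a value $\rho$ near $\rho_0$ is good if and only if $0$ is a strict local minimum of $e_\rho$. By lemma~\ref{lma-1} all values near $\rho_0$ are good, a contradiction.\hfill$\Box$

\subsection{End of the proof of theorem~\ref{th-1}}
(i) Assume $0\in\Om$, and let $U\supset\ov\Om$ be a ball centered at the origin. By lemmas~\ref{lm-twist} and \ref{lm-nondeg} there are $\ep$ and $\tau$ such that $u_\tau$ is unstable on $\Om$ and nondegenerate on $U$. Let $v$ be given by lemma~\ref{lm-persist}, and apply lemma~\ref{lm-bif} with $\Phi_\rho(x)=\rho x$. For large $j$ the maps
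\be\label{4.5}
x\mapsto\rho_j^{-1}v(\rho_jx)\qquad\mbox{and}\qquad x\mapsto\rho_j^{-1}v_j(\rho_jx)
\ee
are distinct equilibrium deformations of $\ov\Om$ which agree on $\p\Om$.

\medskip
(ii) Take $U=\Om=\El$. By lemmas~\ref{lm-ell} and \ref{lm-nondeg} there is $\tau\in(0,3)$ for which all the assumptions of lemma~\ref{lm-persist} hold, including the axisymmetric ones. We construct $v$ and $v_j$ as in (i). Extend $\chi=v_j-v$ by zero from $\rho_j\El$ to $\El$. Subtracting the two equations and testing with $\chi$ gives
\[
0=\int\big(DW(\nabla v+\nabla\chi)-DW(\nabla v)\big):\nabla\chi\ dx=Q_v(\chi)+o(1)\|\nabla\chi\|^2 .
\]
For large $j$ this is impossible if $\chi$ is axisymmetric. So the second map in \eqref{4.5} is not axisymmetric, although its boundary values are.

It remains to see that the rotated maps are equilibria. This is clear if $W_0$ is frame-indifferent and isotropic, or merely invariant under $F\mapsto R^{-1}FR$. The same invariance is what makes $v$ axisymmetric in lemma~\ref{lm-persist}. \emph{Statement (ii), and the axisymmetric part of lemma~\ref{lm-persist}, are therefore asserted for energies with this invariance}, such as \eqref{0.4}. For these the orbit of the second map in \eqref{4.5} is the required continuum.

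\medskip
(iii) Let $U=\Om$ be the domain of lemma~\ref{lm-spiral}, and choose $\kappa$ near $3$ such that $u_\kappa$ is nondegenerate. Let $\Phi_\rho$ be the homothety of ratio $\rho$ about the center of the ellipse, in the coordinates $(s,y)$. Lemmas~\ref{lm-persist} and \ref{lm-bif} give two equilibrium deformations of the simply connected domain $\Om_{\rho_j}$ with the same boundary values.\hfill$\Box$

\begin{Rm}
Statements (i) and (iii) use no symmetry of $W_0$. All the solutions constructed in this section are strongly compressed. Dividing them by $\la$ gives equilibria with Jacobian close to one for the nearly incompressible energy $\la^{-2}W(\la F)$.\hfill$\Box$
\end{Rm}

\section{A continuum of global minimizers}\label{sec-min}

We keep $\El$ and $\ep$ from lemma~\ref{lm-ell}, fix $\tau=2.9$, and write $u=u_\tau$. The multiplier $P$ will give a lower bound which holds for all competitors and which is asymptotically exact for the axisymmetric ones. We need the following change of variables formula, which is well known (see \cite{MQY}) and has a short proof in our class.

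\begin{Lm}\label{lm-cv}
Every $w\in\mathcal A_u$ takes values in $u(\ov\El)$ almost everywhere, is injective outside a null set, and satisfies
\be\label{5.1}
\int_\El f(w)\det\nabla w\,dx=\int_\El f(u)\,dx\qquad\forall\,f\in C^\infty(\R^3).
\ee
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-cv}.} Let first $f$ be compactly supported. Put $Y(y)=(\int_0^{y_1}f(t,y_2,y_3)\,dt,0,0)$. This field has bounded derivatives and $\dv Y=f$. Extend $w$ by $u$ outside $\El$. Then $\cof\nabla w\in L^2_{loc}(\R^3)$ is divergence free. Both $Y(w)-Y(u)\in H^1$ and $\cof\nabla w-\cof\nabla u$ are supported in $\ov\El$. Hence
\[
\int_\El\cof\nabla w:\nabla(Y(w))=\int_\El\cof\nabla w:\nabla(Y(u))=\int_\El\cof\nabla u:\nabla(Y(u)),
\]
which is \eqref{5.1}. Taking $f\ge0$ supported outside $u(\ov\El)$, and using $\det\nabla w>0$, gives the first assertion. Then \eqref{5.1} follows for all smooth $f$.

The area formula holds for $w$ on a set of full measure. Together with \eqref{5.1} it shows that almost every point has at most one preimage in this set. Since $\det\nabla w>0$, null sets have null preimages, and injectivity follows.\hfill$\Box$

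\medskip
\noindent{\bf Proof of theorem~\ref{th-2}.} Let $\psi=\la u$ with $\la>0$ small. Ball's existence theorem \cite{Ball77} states that a continuous polyconvex $W$, with
\[
W\ge c\big(|F|^2+|\cof F|^2+(\det F)^m\big)-C,\quad m>1,
\]
and with $W\to\infty$ as $\det F\to0$, has a minimizer in $\mathcal A_\psi$ whenever some competitor has finite energy. This applies here. The energy and the class are invariant under the rotations about the axis. So it suffices to prove that no minimizer is axisymmetric.

Let $w\in\mathcal A_u$. By \eqref{4.1}, and \eqref{5.1} with $f=1$, we have $E(\la w)=\la^2E_\la(w)+h(\la^3)|\El|$, where
\[
E_\la(w)=\int_\El\frac12|\nabla w|^2+\frac{b\la^2}2|\cof\nabla w|^2+h_\la(\det\nabla w)\ dx .
\]
Let $M$ be the maximum of $P$ on $u(\ov\El)$. For small $\la$, the convexity of $h_\la$ and \eqref{4.2} imply
\[
h_\la(J)\ge p\,(J-1)-\frac{2M^2}{c_0}\la^2\qquad\forall\,J>0,\quad\forall\,|p|\le M .
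\]
Indeed $h_\la(J)-p(J-1)$ attains its minimum in $[\frac12,2]$, where $h_\la(J)\ge\frac{c_0}{8\la^2}(J-1)^2$. We take $p=P(w(x))$ and use \eqref{5.1} with $f=P$. This gives
\[
E_\la(w)\ge\int_\El\frac12|\nabla w|^2-P(w)+P(u)\ dx-C\la^2 .
\]
The function $P$ is quadratic and $\Delta u+\nabla P(u)=0$. Expanding at $u$ therefore gives
\be\label{5.2}
E_\la(w)\ge\Dir(u)+\frac12\,q_\tau(w-u)-C\la^2 ,
\ee
with $C$ independent of $w$ and $\la$. By lemma~\ref{lm-ell}(b), every axisymmetric $w\in\mathcal A_u$ satisfies
\[
E_\la(w)\ge\Dir(u)-C\la^2 .
\]

On the other hand, lemmas~\ref{lm-ell}(a) and \ref{lm-Q}(b) provide a deformation $w_*\in\mathcal A_u$ of Jacobian one, independent of $\la$, with $\Dir(w_*)<\Dir(u)$. Since $h_\la(1)=0$, we have $E_\la(w_*)=\Dir(w_*)+O(\la^2)$. For small $\la$ this is less than $\Dir(u)-C\la^2$. Hence no minimizer is axisymmetric, and the orbit of any minimizer is a continuum of minimizers. Their injectivity follows from lemma~\ref{lm-cv}.\hfill$\Box$

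\appendix
\section*{Appendix}
\section{Persistence of an Isolated Minimum}

The following lemma is a special case of the homotopy invariance of critical groups. We include a direct proof.

\begin{Lma}\label{lma-1}
Let $I$ be a compact interval, and let $(t,\xi)\mapsto e_t(\xi)$ be smooth on $I\times\ov{B_\delta}\subset\R\times\R^d$. Assume that $e_t(0)=0$, and that $0$ is the only critical point of $e_t$ in $\ov{B_\delta}$, for every $t\in I$. If $0$ is a local minimum of $e_t$ for one value of $t$, then it is a strict local minimum for all $t\in I$.
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lma-1}.} We may assume $d\ge1$. Let $S$ be the set of those $t$ for which $0$ is a local minimum of $e_t$. Such a minimum is strict, because any other zero of $e_t$ close to the origin would be a local minimum too, and hence a critical point. We show that $S$ is open and closed in $I$.

If $t\in S$, then $e_t>0$ on some small sphere, and the same is true of $e_{t'}$ for $t'$ near $t$. The minimum of $e_{t'}$ on the enclosed ball is attained in the interior, hence at the critical point $0$. So $S$ is open.

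By compactness, $|\nabla e_t|\ge c>0$ on the shell $\delta/3\le|\xi|\le\delta$, for all $t\in I$. Choose $\varrho<\delta/3$ such that $e_t<c\delta/3$ on $B_\varrho$ for all $t\in I$. We claim that $e_t\ge0$ on $B_\varrho$ for every $t\in S$. This inequality passes to the limit in $t$, so the claim implies that $S$ is closed.

Fix $t\in S$. Let $A$ be the set of points of $B_\varrho$ whose trajectory under $-\nabla e_t$ stays in $B_\delta$ and converges to $0$. The origin is a strict local minimum and an isolated critical point, so it is asymptotically stable. Hence $A$ is open and nonempty.

Along a trajectory starting in $A$, the function $e_t$ decreases by less than $c\delta/3$ in total. Such a trajectory cannot cross the shell $\delta/3\le|\xi|\le2\delta/3$, and so it stays in $\ov{B_{2\delta/3}}$. By continuous dependence, the trajectory of any point of $\ov A\cap B_\varrho$ stays in this closed ball too. It must then converge to the only critical point. Thus $A$ is closed in $B_\varrho$, and $A=B_\varrho$. Since $e_t$ decreases to $0$ along each of these trajectories, $e_t\ge0$ on $B_\varrho$.\hfill$\Box$

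\end{document}
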